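# Approximation of real periodic Sine-Gordon solutions by time-periodic solutions surviving nonintegrable perturbations

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction. The Approximation Problem for the real periodic solutions.
2. The periodic Sine-Gordon equation. Known results.
3. Finite-gap manifolds near an arbitrary solution.
4. Nondegeneracy of the frequencies.
5. Time-periodic solutions. Nonintegrable perturbations.
6. Appendix 1. Estimates for the monodromy matrix.
7. Appendix 2. The choice of the period.

## 1. Introduction. The Approximation Problem for the real periodic solutions.

Finite-gap solutions, introduced by Novikov [N], are meant to serve nonlinear equations as trigonometric polynomials serve linear ones. For KdV two theorems justify this role. Finite-gap solutions approximate every solution with the same period [MO]. Most of them survive small Hamiltonian perturbations (see [Ku, KP], and [BKM] for the defocusing Nonlinear Schrödinger equation). Both theorems use the self-adjointness of the Lax operator.

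The Lax operator of the Sine-Gordon (SG) equation

$$u_{tt}-u_{xx}+\sin u=0,\qquad u(x+L,t)=u(x,t)+2\pi n,\tag{1}$$

is not self-adjoint. Its finite-gap solutions were constructed in [KK], and the real ones were selected in [Ch, DN, EF]. Grinevich and Novikov [GN] described the real tori effectively and calculated the **topological charge** $n$ (see also the survey [GN2]). They valued this quantity because it is still conserved by nonintegrable equations such as

$$u_{tt}-u_{xx}+\sin u+W_u(x,u)=0,\tag{2}$$

where $W$ has period $L$ in $x$ and period $2\pi$ in $u$. The double SG equation and the inhomogeneous Josephson junction are examples. One would like to know whether the solutions themselves survive, and how much of the phase space they account for.

**Problem.** *Can every real solution of (1) be approximated by finite-gap solutions with the same period and charge? Can these be chosen so that they survive the perturbation (2)?*

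Approximation theorems are known for the focusing Nonlinear Schrödinger equation [G, KlK] and for the spectral data of the complex elliptic Sinh-Gordon equation [Kl]. KAM theory for SG was developed in [BiK, BoK, Ku]; see also [Bi]. In [BoK, Ku] the solutions have Dirichlet or Neumann symmetry, and the nondegeneracy of their frequencies is verified at small amplitude. This does not reach a general real solution. For $n\ne0$ there are no small solutions, and the real tori change type when the spectral curve passes through a singular one.

We answer both questions positively, for every $L$, every $n$ and arbitrary energy. The main result (Theorem 3) is the following.

> *For every nonempty open subset of the energy space there are $T,\varepsilon>0$ such that every equation (2) with $\|W\|_{C^5}<\varepsilon$ has a solution of period $T$ in time starting in this subset.*

Thus the periodic orbits of SG are dense, and those of (2) become dense as $W\to0$. To our knowledge both statements are new. The number $\varepsilon$ depends on the subset: we do not claim density for a fixed $W\neq0$.

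The main step is Section 4. We show that the dispersion relation determines the quasimomentum as a function of the spectral parameter. We then show that, from a suitable starting point, every remaining degeneracy of the frequencies is removed by opening at most three gaps. No continuation from small amplitudes is needed.

Several tools are borrowed. Gaps are closed by means of perturbed Fourier coefficients, as in [KlK]. Isoperiodic deformations and the differential $\delta p\,dq-\delta q\,dp$ come from [Kr, GS]. Badly approximable periods were used for wave equations in [McK, Ba]. The final reduction to a critical manifold is classical (see [ACE]).

## 2. The periodic Sine-Gordon equation. Known results.

### 2.1. Zero curvature representation. The monodromy matrix.

The **energy space** $X_n$ consists of the Cauchy data $\mathbf u=(u,u_t)\in H^1_{loc}\times L^2_{loc}$ with $u(x+L)=u(x)+2\pi n$ and $u_t(x+L)=u_t(x)$. It is an affine Hilbert space. Equation (1) defines a smooth flow on it, and this flow preserves smoothness of the data.

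**Definition 1.** A solution is **$T$-periodic** if $e^{iu(x,t+T)}=e^{iu(x,t)}$.

Put

$$I=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad K=IJ,\quad w=u_x+u_t,\quad\lambda=z^2 .$$

After conjugation by $\mathrm{diag}(1,z)$, the linear systems used in [GN] become

$$\Phi_x=\mathcal U_-\Phi,\quad\Phi_t=\mathcal U_+\Phi,\qquad \mathcal U_\pm=\tfrac14\left(wI+zJ\pm z^{-1}e^{uI}J\right).\tag{3}$$

Normalize $\Phi(0,0,z)=1$. The **monodromy matrix**

$$M(z)=\Phi(L,0,z)=m_0+m_1J+m_2I+m_3K$$

is holomorphic in $z\ne0$ and in the complexified data, and $\det M=1$. Its diagonal entries are even in $z$, and the other two are odd. For real data and real $z$ all $m_j$ are real. A shift of the solution in $x$ or $t$ conjugates $M$ by $\Phi$.

Let $\tilde M$ be the monodromy matrix of the data $(-u,u_t)$. The substitution $\Phi=e^{uI/2}\tilde\Phi$ gives

$$M(z)=(-1)^ne^{u(0)I/2}\,\tilde M(-1/z)\,e^{-u(0)I/2}.\tag{4}$$

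The following standard estimates are proved in Appendix 1.

**Lemma 1.** *Let $|z|\ge1$.*

*(a) On bounded sets of complexified data, $e^{-|\mathrm{Im}\,z|L/4}M(z)$ is bounded and Lipschitz in the data, uniformly in $z$. On such sets $M(z)-e^{zLJ/4}$ is also bounded in $L^2$ of the half-strip $\mathrm{Re}\,z\ge1$, $|\mathrm{Im}\,z|\le2/L$.*

*(b) For smooth data, $\Phi(x,0,z)=e^{zxJ/4}+O(|z|^{-1}e^{|\mathrm{Im}\,z|x/4})$ on $0\le x\le L$. For arbitrary data, $M(z)=e^{zLJ/4}+o(e^{|\mathrm{Im}\,z|L/4})$ as $z\to\infty$.*

### 2.2. Real finite-gap solutions.

Write $f^*(z)=\overline{f(\bar z)}$. Let $P(\lambda)$ be a real polynomial of degree less than $g$. Let $Q(\lambda)$ be monic of degree $g$ with $Q(0)\neq0$, and let $c=\pm|Q(0)|$. Put

$$\Xi=\begin{pmatrix}-i\lambda P&zQ\\-zQ^*&i\lambda P\end{pmatrix},\qquad R(\lambda)=\det\Xi=\lambda^2P^2+\lambda QQ^*.\tag{5}$$

Suppose that the roots of $R$ are simple. Then none of them is positive, and the curve $\Gamma:\mu^2=R(\lambda)$ has genus $g$. In the terminology of [GN], $P$ is an admissible polynomial and $D=\{Q=0,\ \mu=\lambda P\}$ is an admissible divisor. We use three facts from [Ch, DN, EF, GN].

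**A.** Let $P_{g-1}$ be the coefficient of $\lambda^{g-1}$ in $P$. The system

$$\Xi_x=[\mathcal U_-,\Xi],\quad \Xi_t=[\mathcal U_+,\Xi],\qquad e^{iu}=Q(0)/c,\quad w=-P_{g-1}\tag{6}$$

is the polynomial form of the Dubrovin equations. It defines the real finite-gap solution with spectral data $(\Gamma,D)$ and the chosen sign of $c$.

**B.** Near $\infty$ and $0$ let $z$ be the branch of $\sqrt\lambda$ with $\mu\sim z^{2g+1}$ and $\mu\sim cz$, respectively. The quasimomentum $p$ and the quasienergy $q$ are the Abelian integrals with real periods which are regular outside $0,\infty$ and satisfy

$$p,\ q=\frac z4+O(z^{-1})\ \text{ at }\infty,\qquad -p,\ q=\frac1{4z}+O(1)\ \text{ at }0.\tag{7}$$

Their differentials have the form

$$dp=\frac{A(\lambda)\,d\lambda}{\lambda\mu},\quad dq=\frac{B(\lambda)\,d\lambda}{\lambda\mu},\qquad 8A=\lambda^{g+1}+\dots+c,\quad 8B=\lambda^{g+1}+\dots-c,$$

with real $A,B$. The **group velocity** $v=dq/dp=B/A$ is a rational function with

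$$v(\infty)=1,\qquad v(0)=-1.\tag{8}$$

There is a canonical basis $a_j,b_j$ in which the $a_j$ are closed curves reversed by the involution $\tau(\lambda,\mu)=(\bar\lambda,\bar\mu)$. The periods of $dp$ and $dq$ over any curve reversed by $\tau$ are both real and imaginary, so they vanish. Put

$$\kappa_j=\frac1{2\pi}\oint_{b_j}dp,\qquad \nu_j=\frac1{2\pi}\oint_{b_j}dq .$$

**C.** The admissible divisors form finitely many tori. The real part $\theta$ of the Abel map, taken with a suitable sign, identifies each of them with $\mathbb R^g/\mathbb Z^g$. The solutions belonging to one torus are

$$u_\theta(x,t)=U(\theta+x\kappa+t\nu),\tag{9}$$

where $U$ is smooth and real on $\mathbb R^g$ and $e^{iU}$ is $\mathbb Z^g$-periodic. The winding numbers of $e^{iU}$ are the basic charges calculated in [GN].

## 3. Finite-gap manifolds near an arbitrary solution.

Fix a smooth point $\mathbf u_0\in X_n$. Let $k$ be large, and let the data lie in a small complex ball around $\mathbf u_0$, independent of $k$. By Lemma 1 and Rouché's theorem, $m_1$ has exactly one zero $z_k$ in the disc $|z-4\pi k/L|<1/L$. This zero is simple, analytic in the data, and real for real data. Put

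$$F_k=(m_2(z_k),m_3(z_k)).$$

The same construction for $\tilde M$ gives a zero $\tilde z_k$ and a pair which we call $F_{-k}$. Put $z_{-k}=-1/\tilde z_k$ and $\lambda_{\pm k}=z_{\pm k}^2$. For real data and large $|k|$ the numbers $\lambda_k$ are positive and distinct. The equation $F_k=0$ means that $M(z_k)=\pm1$.

**Lemma 2.** *Let $\mathcal O$ be a sufficiently small real ball around $\mathbf u_0$, and let $N$ be sufficiently large. Then $(F_k)_{|k|>N}\in\ell^2$, together with $4N+2$ affine functions, form an analytic coordinate system on $\mathcal O$. Its image contains the origin.*

*Proof.* By Lemma 1(a) and the mean value inequality, $(F_k)$ is bounded in $\ell^2$ on the complex ball. Hence it is analytic as a map into $\ell^2$.

At $\mathbf u_0$, Lemma 1(b) shows that $z_k-4\pi k/L$, $F_k$ and $\partial_zm_{2,3}(z_k)$ are $O(1/k)$. From $\delta M=M\int_0^L\Phi^{-1}\,\delta\mathcal U_-\,\Phi\,dx$ we get, at $\mathbf u_0$,

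$$\delta F_{\pm k}=\frac{(-1)^k}4\int_0^L(\delta u_t\pm\delta u_x)\left(\cos\frac{2\pi kx}L,\ \sin\frac{2\pi kx}L\right)dx+O\!\left(\frac{\|\delta\mathbf u\|}k\right).$$

Apply the main terms, for all $k\ge1$, to $\delta\mathbf u=\mathbf u-\mathbf u_0$, and add the means of $\delta u$ and $\delta u_t$. This gives Hilbert coordinates on $X_n$. Replace those with $k>N$ by $F_{\pm k}$.

The resulting maps $\Theta_N$ are analytic and bounded uniformly in $N$. They satisfy $\Theta_N(\mathbf u_0)=O(N^{-1/2})$ and $d\Theta_N(\mathbf u_0)=1+O(N^{-1/2})$. The inverse function theorem therefore applies with radii independent of $N$. ∎

Fix such $\mathcal O$ and $N\geq1$.

**Definition 2.** Let $S$ be a finite set of indices with $|k|>N$. The remaining indices with $|k|>N$ are called **closed**. We denote by $\mathcal M_S$ the set of points of $\mathcal O$ at which $F_k=0$ for all closed $k$.

By Lemma 2, $\mathcal M_S$ is a nonempty analytic manifold of dimension $2g$, where $g=2N+1+|S|$.

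**Lemma 3.** *On $\mathcal M_S$ we have $M=m_0+h(\lambda)\,\Xi$, where $\Xi$ has the form (5) and depends analytically on the data. The zeroes of $h$ are simple and are exactly the closed $\lambda_k$, and $R(\lambda_k)>0$ at these points. The solution is smooth and satisfies (6). In particular, $\Xi$ and $c$ determine it modulo $2\pi$.*

*Proof.* Consider the circles $|z|^{\pm1}=4\pi(j+\frac12)/L$ with $j$ large. By Lemma 1(b) and (4), the winding numbers of $M_{12}$ on them are $\pm(2j+1)$. So $M_{12}/z$, as a function of $\lambda$, has $2j+1$ zeroes between them. Of these, $2(j-N)-|S|$ are closed points $\lambda_k$, which are simple zeroes. Exactly $g$ zeroes remain.

Let $Q$ be the monic polynomial with these $g$ zeroes. Put $h=M_{12}/(zQ)$ and $\Xi=(M-m_0)/h$. Contour integration shows that they depend analytically on the data.

The matrix $\Xi$ is holomorphic for $z\ne0$. On the large and on the small circles, respectively,

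$$\Xi=z^{2g+1}(J+o(1)),\qquad \Xi=cz\,(e^{u(0)I}J+o(1)),\quad c=Q(0)e^{-iu(0)}.\tag{10}$$

Hence $\Xi$ is a polynomial in $z$ with these extreme terms. Since $M_{21}=-M_{12}^*$, the monic polynomial $-\Xi_{21}/z$ has the same zeroes as $Q^*$, and so equals $Q^*$. It follows that $h=h^*$ and that $c$ is real. Parity now gives (5). At a closed point $Q(\lambda_k)\ne0$, so $R(\lambda_k)>0$.

The matrix $\Xi(x)=\Phi\,\Xi\,\Phi^{-1}$ is obtained from the monodromy matrix of the shifted data by subtracting the same $m_0$ and dividing by the same $h$. It therefore satisfies (10) with the same $c$ and with $u(x)$ in the exponent. In particular $e^{iu(x)}=Q(0;x)/c$. The coefficient of $z^{2g+1}$ in $\Xi_x=[\mathcal U_-,\Xi]$ gives $w=-P_{g-1}$.

Thus $\Xi(x)$ solves a polynomial ordinary differential equation, and the data are smooth. The same argument then applies to shifts in $t$. ∎

**Lemma 4.** *On $\mathcal M_S$ the eigenvalue $\rho=m_0+ih\mu$ of $M$ has the form $e^{iLp}$, where $p$ is meromorphic at $0,\infty$ and satisfies (7). If the roots of $R$ are simple, then $p$ is the quasimomentum, and $L\kappa\in\mathbb Z^g$.*

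*If in addition the solution is $T$-periodic, then $G=\Phi(0,T,z)$ commutes with $\Xi$ and has eigenvalues $e^{\pm iTq}$. The mean of $\cos u$ over both periods is*

$$\bar m=2\lim_{z\to\infty}z(q-p).\tag{11}$$

*Proof.* Let $(\varphi_1,\varphi_2)$ solve (3) and be an eigenvector of $\Xi(x,t)$ with eigenvalue $i\mu$. Then $\varphi_2/\varphi_1=i(\mu+\lambda P)/(zQ)$, and the derivatives of $\log\varphi_1$ in $x$ and in $t$ are

$$\tfrac14\left(iw+(z\mp z^{-1}e^{iu})\,\varphi_2/\varphi_1\right).$$

By (6), they equal $iz/4+O(z^{-1})$ at $\infty$ and $\mp i/(4z)+O(1)$ at $0$. Integration over a period gives the asymptotics of the eigenvalues of $M$ and $G$.

These eigenvalues are single-valued, holomorphic and nonzero outside $0,\infty$. Their logarithmic differentials, divided by $iL$ and $iT$, thus have real periods, and so coincide with $dp$ and $dq$. The matrix $G$ commutes with $\Xi$ because it commutes with $M$.

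Finally, $(\partial_t-\partial_x)\log\varphi_1=ie^{iu}/(2z)+O(z^{-2})$ at $\infty$. Averaging gives (11). ∎

From now on $\delta$ denotes the derivative along a tangent vector of $\mathcal M_S$ at fixed $\lambda$, and a prime denotes $d/d\lambda$.

**Definition 3.** A point of $\mathcal M_S$ is **regular** if the roots of $R$ are simple and the variations $\delta p$ are exactly the functions

$$\delta p=\lambda C(\lambda)/\mu,\qquad C\text{ a real polynomial},\quad \deg C<g.\tag{12}$$

**Lemma 5.** *The regular points form an open dense subset of $\mathcal M_S$. At a regular point, $\delta p=0$ if and only if $\delta R=0$. The polynomial $A$ vanishes neither at the roots of $R$ nor at the closed $\lambda_k$.*

*Proof.* On an open dense set, the multiplicities of the roots of $R$ and the rank $g'$ of the map $\mathbf u\mapsto R$ are locally constant. For given $R$ and $P$, formula (5) leaves finitely many choices of $Q$ and $c$. By Lemma 3 the fibres of this map therefore have dimension at most $g$. Hence $g'\ge g$.

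On this set write $R=R_0R_1^2$, where $R_0$ has simple roots, and let $g_0\le g$ be the genus of the curve $\mu_0^2=R_0$. The function $\delta p=\delta\rho/(iL\rho)$ is single-valued on this curve. Outside $0,\infty$ it has at most simple poles, located at the branch points.

By (7) it vanishes at $\infty$. It also vanishes at $0$: since $\rho(\lambda,-\mu)=\rho(\lambda,\mu)^{-1}$, the constant term of $p$ at $0$ lies in $\pi\mathbb Z/L$. So $\delta p\,d\lambda/\lambda$ is a holomorphic differential with real coefficients.

If $\delta p=0$, then $\delta m_0=0$. The identity $m_0^2+h^2R=1$ then gives $\delta R/R=-2\delta h/h$. Since $h$ and $R$ have no common zeroes and $\deg\delta R<\deg R$, we get $\delta R=0$. Consequently $g'\le g_0$.

We conclude that $g'=g_0=g$, so the points of our dense set are regular. Regularity is an open condition. At a regular point $\delta R=0$ implies $\delta p=0$, because the curve determines $p$.

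Near a root $E\ne0$ of $R$,

$$p=p(E)+\mathrm{const}\cdot A(E)(\lambda-E)^{1/2}+O((\lambda-E)^{3/2}),\qquad p(E)\in\pi\mathbb Z/L .$$

If $A(E)=0$, no $\delta p$ has a pole at $E$, which contradicts (12). Also $A(0)=c/8\neq0$. At a closed point $\sin Lp=h\mu$ has a simple zero, so $p'(\lambda_k)\ne0$. ∎

Smooth data are dense in $X_n$, and $\mathcal O$ may be arbitrarily small. We have proved:

**Theorem 1.** *For every $L>0$ and $n\in\mathbb Z$, the Cauchy data of real finite-gap solutions with nonsingular spectral curves, period $L$ and charge $n$ are dense in $X_n$.*

## 4. Nondegeneracy of the frequencies.

Consider a regular point of $\mathcal M_S$. Continue $q$ from $\infty$ along the positive half-line on the sheet $\mu>0$. For closed $k$ we call

$$\Omega_k=q(\lambda_k)/\pi$$

a **normal frequency**. Since $p(\lambda_k)\in\pi\mathbb Z/L$ does not vary,

$$\delta\lambda_k=-\frac{\delta p}{p'}(\lambda_k),\qquad \pi\,\delta\Omega_k=(\delta q-v\,\delta p)(\lambda_k).\tag{13}$$

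The expression $\delta q-v\,\delta p$ is the variation of $q$ at fixed $p$. It is an Abelian integral with zero $a$-periods, regular at $0$ and vanishing at $\infty$. At a branch point $E\neq0,\infty$ the singular parts of $\delta p$ and $\delta q$ are those of $-p'\delta E$ and $-q'\delta E$, and they cancel. Hence *$\delta q-v\,\delta p$ can have poles only over the zeroes of $A$.*

Put $y=\lambda+\lambda^{-1}$ and $y_k=y(\lambda_k)$.

**Definition 4.** A **relation** is a pair $(C,r)$, where $C$ is a real polynomial of degree less than $g$ and $r=sy/32+b$ with real $s,b$, such that

$$AY+\lambda BC=rR\tag{14}$$

for some polynomial $Y$.

**Lemma 6.** *Suppose that $\delta\nu=s\nu$, and define $C$ by (12). Then there is a relation $(C,r)$ with this value of $s$, and for all closed $k$*

$$\pi(s\Omega_k-\delta\Omega_k)=\frac{r(\lambda_k)}{\lambda_k\,p'(\lambda_k)}.\tag{15}$$

*Proof.* The integral $\chi=sq-\delta q$ has no periods. It is odd under $\mu\to-\mu$ and has at most simple poles, located at the branch points. Thus $\chi=Y/\mu$ with a polynomial $Y$. The differential

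$$\chi\,dp+\delta p\,dq=\frac{AY+\lambda BC}{R}\,\frac{d\lambda}\lambda$$

is regular at the branch points $E\ne0,\infty$, by the cancellation noted above. By (7) its leading terms are $s\,d\lambda/32$ at $\infty$ and $s\,d\lambda/(32\lambda^2)$ at $0$. So it equals $r\,d\lambda/\lambda$ with $r$ as in Definition 4. Dividing by $dp$ and using (13), we get (15). ∎

Our aim is a point at which every nonzero relation has $s\ne0$ and $r(\lambda_k)\ne0$ for all closed $k$. The next lemma will exclude $r=0$.

**Lemma 7.** *Suppose that two nonsingular spectral curves have the same dispersion relation, that is, $q$ is the same function of $p$ near $\infty$ on both. Then $p$ is the same function of $\lambda$ near $\infty$ on both.*

*Proof.* Mark the objects of the second curve with a tilde. The equation $p=\tilde p$ defines a holomorphic germ $\tilde\lambda(\lambda)$ at $\infty$ with $\tilde\lambda/\lambda\to1$. By assumption $v(\lambda)=\tilde v(\tilde\lambda)$. Both functions are rational and, by (8), nonconstant. So the germ is algebraic.

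Let $\Sigma$ be its compact Riemann surface. The functions $\lambda,\tilde\lambda$ are meromorphic on $\Sigma$, and the identities $v=\tilde v$ and $(dp)^2=(d\tilde p)^2$ hold everywhere on it.

On the $\lambda$-sphere, $(dp)^2=A^2d\lambda^2/(\lambda^2R)$ has triple poles at $0,\infty$ and at most simple poles elsewhere. At a point of $\Sigma$ where $\lambda$ has a zero or a pole of order $e$, its pullback has a pole of order $e+2$. All other poles of the pullback are simple. The same is true for $\tilde\lambda$.

By (8), the value of $v=\tilde v$ at such a point tells zeroes from poles. Therefore $\lambda$ and $\tilde\lambda$ have the same divisor on $\Sigma$, and $\tilde\lambda=\lambda$. ∎

We now describe what happens to relations when gaps are opened. Let $S'$ be a finite set of closed indices, possibly empty, and put $\Pi=\prod_{j\in S'}(\lambda-\lambda_j)$. By Lemma 5, our point $\mathbf u$ is a limit of regular points $\hat{\mathbf u}\in\mathcal M_{S\cup S'}$. Their objects are marked with a hat.

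**Lemma 8.** *As $\hat{\mathbf u}\to\mathbf u$, we have $\hat R\to\Pi^2R$, $\hat A\to\Pi A$ and $\hat B\to\Pi B$.*

*Suppose also that $v'(\lambda_j)\ne0$ for $j\in S'$, and that relations $(\hat C,\hat r)$ converge to $(C,r)$. Then*

$$AY+\lambda BC=r\,\Pi R\tag{16}$$

*for some polynomial $Y$, and for $j\in S'$*

$$\operatorname*{res}_{\lambda_j}\frac{C\,d\lambda}{\Pi A}=\sigma_j\,r(\lambda_j),\qquad\sigma_j=\frac2{\lambda_j^3\,p'(\lambda_j)^2\,v'(\lambda_j)}\neq0.\tag{17}$$

*Proof.* Regarded as a point of $\mathcal M_{S\cup S'}$, the point $\mathbf u$ has the matrix $\Pi\,\Xi$. Hence $\hat R\to\Pi^2R$ and $\hat c\to\Pi(0)c$. Near each $\lambda_j$, $j\in S'$, the polynomial $\hat R$ has two conjugate nonreal roots.

Take the $a$-cycles of $\Gamma$, drawn away from these points, and a small fixed circle around each $\lambda_j$. All these curves are reversed by $\tau$, so the periods of $d\hat p$ and $d\hat q$ over them vanish. This is a square linear system for the middle coefficients of $\hat A$, and likewise of $\hat B$.

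The limit system is nondegenerate. Indeed, a differential $C\,d\lambda/(\Pi\mu)$ with $\deg C<g+|S'|$, no residues and zero $a$-periods is zero. The polynomials $\Pi A$ and $\Pi B$ solve the limit systems. This proves the first assertion, and (16) follows from (14).

Write the two roots near $\lambda_j$ as $e\pm\sqrt\epsilon$. In a fixed disc around $\lambda_j$,

$$\hat p'=\frac{f_1(\lambda)}{\sqrt{(\lambda-e)^2-\epsilon}},\qquad \hat q'=\frac{f_2(\lambda)}{\sqrt{(\lambda-e)^2-\epsilon}},$$

where $f_1,f_2$ are holomorphic and converge to $(\lambda-\lambda_j)p'$ and $(\lambda-\lambda_j)q'$. The vanishing of the periods over the circle gives

$$f_\alpha(e)+\tfrac14\epsilon f_\alpha''(e)=O(\epsilon^2),\qquad \alpha=1,2.$$

Let $\hat\lambda$ be the simple zero of $\hat A$ near $\lambda_j$. With derivatives of $p,q,v$ taken at $\lambda_j$, we obtain

$$\hat\lambda-e=\epsilon\left(\frac{p''}{2p'}+o(1)\right),\qquad f_2(\hat\lambda)=-\frac\epsilon2\left(q''-\frac{q'p''}{p'}+o(1)\right)=-\frac\epsilon2\,(p'v'+o(1)).$$

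In particular $\hat B(\hat\lambda)\ne0$. Evaluating (14) at $\hat\lambda$, we find

$$\frac{\hat C(\hat\lambda)}{\hat A'(\hat\lambda)}=\operatorname*{res}_{\hat\lambda}\frac{\hat r\,d\lambda}{\lambda^3\hat p'\hat q'}=\frac{\hat r(\hat\lambda)\,\big((\hat\lambda-e)^2-\epsilon\big)}{\hat\lambda^3f_1'(\hat\lambda)f_2(\hat\lambda)}\ \longrightarrow\ \sigma_j\,r(\lambda_j).$$

The left side tends to the residue in (17). ∎

**Lemma 9.** *For some $S$ there is a regular point of $\mathcal M_S$ at which:*

*(i) $v'(\lambda_k)\ne0$ for all closed $k$;*

*(ii) there is no nonzero relation with $r=0$;*

*(iii) the numbers $y_k$, for closed $k$, are distinct.*

*Proof.* (i) Among the regular points of all the manifolds $\mathcal M_S$, consider those for which the sum of the local degrees of $v$ at $0$ and $\infty$ is least. Among these choose one with the fewest closed $k$ such that $v'(\lambda_k)=0$. The number of such $k$ is finite, since $v$ is rational and nonconstant.

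By Lemma 8, $\hat v\to v$ uniformly near $0$, near $\infty$, and near each closed $\lambda_k$ with $k\notin S'$. The local degrees at $0,\infty$ cannot increase, and by minimality they cannot decrease. So $\hat v$ has no critical points in fixed punctured neighborhoods of $0$ and $\infty$. These neighborhoods contain all but finitely many $\lambda_k$.

Hence no new closed point becomes critical. If some closed $\lambda_j$ were critical, the choice $S'=\{j\}$ would lower their number. Thus (i) holds at the chosen point. Taking $S'=\emptyset$, we see that it holds on a neighborhood in $\mathcal M_S$.

(ii) This condition is open. Suppose that it fails on an open set. On a smaller open set the relations with $r=0$ form a space of constant dimension. By (12) there is then a smooth vector field for which $(C,0)$ is a relation with $C\ne0$.

For this field $v\,\delta p=-Y/\mu$ has no poles over the zeroes of $A$. So $\delta q-v\,\delta p$ is a holomorphic integral with zero $a$-periods which vanishes at $\infty$. It is therefore zero, and the dispersion relation is constant along the integral curves. By Lemma 7, $\delta p=0$, which contradicts $C\neq0$. Thus (ii) holds on an open dense set.

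(iii) For $k\ne l$, the equality $y_k=y_l$ means $\lambda_k\lambda_l=1$. By (13),

$$\delta\log\lambda_k=-\lambda_kC(\lambda_k)/A(\lambda_k).$$

Since $g\ge2$, we can choose $C$ with $C(\lambda_k)=0\ne C(\lambda_l)$. So each equality holds on a nowhere dense set, and Baire's theorem completes the proof. ∎

**Theorem 2.** *For some $S$ there is a nonempty open set of regular points of $\mathcal M_S\subset\mathcal O$ on which:*

*(a) $\delta\nu=0$ implies $\delta R=0$, so that $\nu_1,\dots,\nu_g$ are local coordinates on the family of spectral curves;*

*(b) $\delta\nu=\nu$ implies $\delta\Omega_k\ne\Omega_k$ for every closed $k$.*

Part (a) is the Kolmogorov condition. Part (b) excludes every identical resonance $\Omega_k\equiv l\cdot\nu$.

*Proof.* Start from the point $\mathbf u$ of Lemma 9. For a given $S'$, consider all limits $(C,r)$ of relations of norm one at regular points $\hat{\mathbf u}\to\mathbf u$.

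Every such limit has $r\ne0$. Otherwise (17) would show that $\Pi$ divides $C$. By (16) it would also divide $Y$, and $(C/\Pi,0)$ would be a nonzero relation at $\mathbf u$, contrary to (ii).

We shall choose $S'$ so that every limit satisfies

$$s\ne0,\qquad r(\lambda_k)\ne0\quad\text{for all closed }k\notin S'.\tag{18}$$

This suffices. Since $y_k\to\infty$ uniformly on $\mathcal O$ as $|k|\to\infty$, compactness shows that (18) then holds for all nonzero relations at all regular $\hat{\mathbf u}$ near $\mathbf u$. Lemmas 5 and 6 give (a) and (b) on $\mathcal M_{S\cup S'}$.

*Case 1: $A$ and $B$ have a common zero $\lambda_*$.* By Lemma 5, $\Pi R$ does not vanish at $\lambda_*$. So (16) gives $r(\lambda_*)=0$, and $r$ is a nonzero multiple of $y-y(\lambda_*)$. By (iii), at most one closed $k$ has $y_k=y(\lambda_*)$. Take $S'=\{k\}$ if there is one, and $S'=\emptyset$ otherwise.

*Case 2: $A$ and $B$ are coprime.* The residues of $C\,d\lambda/(\Pi A)$ at finite points add up to zero, because $\deg C\le\deg(\Pi A)-2$. We calculate them from (16) and (17) and get $\Lambda_{S'}(r)=0$, where

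$$\Lambda_{S'}(r)=\sum_{A=0}\operatorname{res}\frac{rR\,d\lambda}{\lambda AB}+\sum_{j\in S'}\sigma_j\,r(\lambda_j).$$

This is a linear functional on the plane spanned by $1$ and $y$. Condition (18) holds provided that $\Lambda_{S'}(1)\ne0$ and the ratio $\Lambda_{S'}(y)/\Lambda_{S'}(1)$ differs from $y_k$ for all closed $k\notin S'$.

Since $\sigma_j\ne0$, there is a set $S'$ with at most one element and $\Lambda_{S'}(1)\ne0$. Suppose that the ratio equals $y_k$ for some closed $k\notin S'$. Then $\Lambda_{S'}$ is a multiple of evaluation at $\lambda_k$, and so is $\Lambda_{S'\cup\{k\}}$.

If the latter functional is nonzero, the set $S'\cup\{k\}$ works by (iii). If it is zero, add one more closed index $j$. The functional becomes $r\mapsto\sigma_jr(\lambda_j)$, and this set works by (iii). ∎

**Example.** The formula for $\Lambda_{S'}$ can be checked at the equilibrium $u=0$. There $R=\lambda$, $A=(\lambda+1)/8$ and $B=(\lambda-1)/8$. We get $\sigma_j=64$ and $\Lambda_{S'}(1)=32(2|S'|-1)$. The factor $2|S'|-1$ is, up to sign, the determinant of the matrix $(2-\delta_{jk})$ which appears in the quartic Birkhoff normal form.

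## 5. Time-periodic solutions. Nonintegrable perturbations.

**Theorem 3.** *Let $L>0$ and $n\in\mathbb Z$, and let $\mathcal O\subset X_n$ be a nonempty open set. There are $T>0$ and $\varepsilon>0$ with the following property. For every real $W\in C^5(\mathbb R/L\mathbb Z\times\mathbb R/2\pi\mathbb Z)$ with $\|W\|_{C^5}<\varepsilon$, equation (2) has a $T$-periodic solution with Cauchy data in $\mathcal O$. This solution is smooth if $W$ is smooth, and it is finite-gap if $W=0$.*

*Proof.* We may assume that $\mathcal O$ is a ball as in Lemma 2. We first construct a torus filled with $T$-periodic solutions of (1). We then study the linearized equation, and finally perturb.

On the open set of Theorem 2, the analytic map $\mathbf u\mapsto(\nu,\theta)$ has locally finite fibres, by (a) and fact C. So it has rank $2g$ somewhere. We obtain a coordinate neighborhood in $\mathcal M_S$ containing $\mathcal V\times\mathcal B$, where $\mathcal V$ is an open set of vectors $\nu$ and $\mathcal B$ is a closed ball of angles $\theta$.

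Choose $\nu_0\in\mathcal V$ with rationally independent components. Its orbits on $\mathbb R^g/\mathbb Z^g$ all enter the interior of $\mathcal B$ within a bounded time. The same is true for a nearby rational vector $\ell/T_0\in\mathcal V$, where $\ell\in\mathbb Z^g$.

For $T$ near $T_0$, take the real torus which contains $\{\ell/T\}\times\mathcal B$. By (9), all its solutions $u_\theta$ are $T$-periodic and have period $L$ and charge $n$. Each of them passes, modulo $2\pi$, through the compact subset $\{\ell/T\}\times\mathcal B$ of $\mathcal O$.

The derivative $\delta=-T\,d/dT$ satisfies $\delta\nu=\nu$. By Theorem 2(b),

$$\frac{d(T\Omega_k)}{dT}=\Omega_k-\delta\Omega_k\ne0 .$$

So the condition

$$T\Omega_k\notin\mathbb Z\quad\text{for all closed }k\tag{19}$$

excludes only countably many $T$.

By (11), the mean $\bar m$ of $\cos u_\theta$ does not depend on $\theta$ and is analytic in $T$. Apply Lemma 12 of Appendix 2 with $\omega=L/T$ and $\beta=(L/2\pi)^2\bar m$. It gives a period $T$ near $T_0$ and a number $\gamma>0$ such that $L/T$ is irrational, (19) holds, and

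$$|d(j,k)|\ge\gamma,\qquad d(j,k)=\left(\frac{2\pi k}L\right)^2-\left(\frac{2\pi j}T\right)^2+\bar m,\tag{20}$$

for all but finitely many $(j,k)\in\mathbb Z^2$. Fix this $T$.

Let $\mathbb T=\mathbb R/L\mathbb Z\times\mathbb R/T\mathbb Z$, $\Box=\partial_t^2-\partial_x^2$ and $\mathcal L_\theta=\Box+\cos u_\theta$.

**Lemma 10.** *For every $\theta$, the functions $\partial_{\theta_j}u_\theta$, $j=1,\dots,g$, form a basis of the smooth solutions of $\mathcal L_\theta\zeta=0$ on $\mathbb T$.*

*Proof.* After a shift in time we may assume that $\theta\in\mathcal B$. The given functions are solutions. They are independent because $(\nu,\theta)$ are coordinates.

Let $\zeta$ be any solution, and let $\delta$ be the derivative in $X_n$ along its Cauchy data. Fix a closed $k$. The flow over time $T$ conjugates $M$ by $G$. Since $M(z_k)=\pm1$ and $\zeta$ is $T$-periodic,

$$\delta M(z_k)=G\,\delta M(z_k)\,G^{-1}.$$

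By Lemma 4 and (19), the eigenvalues $e^{\pm i\pi T\Omega_k}$ of $G(z_k)$ are distinct. The matrices $\delta M(z_k)$ and $\partial_zM(z_k)\neq0$ commute with $G(z_k)$, and they are traceless because $\det M=1$. So the first is a multiple of the second.

For $k>0$, the total variation $\delta M+\delta z_k\,\partial_zM$ is thus a multiple of $\partial_zM(z_k)$. Its $J$-component is zero by the definition of $z_k$, whereas $\partial_zm_1(z_k)\ne0$. So the total variation vanishes, and $\delta F_k=0$. For $k<0$ the same argument applies to $\tilde M$, by (4).

Hence the Cauchy data of $\zeta$ are tangent to $\mathcal M_S$. On this manifold the flow over time $T$ is, modulo $2\pi$, the map $(\nu,\theta)\mapsto(\nu,\theta+T\nu-\ell)$. A vector fixed by its differential has $\delta\nu=0$. ∎

Let $E^s=\{\zeta\in H^s(\mathbb T):\Box\zeta\in H^s(\mathbb T)\}$, with the graph norm.

**Lemma 11.** *For $s\ge0$ the operator $\mathcal L_\theta:E^s\to H^s$ is Fredholm of index zero. Its kernel consists of smooth functions, and its range is the $L^2$-orthogonal complement of the kernel.*

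*Proof.* Let $\mathcal D$ be the Fourier multiplier $d(j,k)$, with the finitely many exceptional values in (20) replaced by $\gamma$. It is an isomorphism $E^s\to H^s$. Up to an operator of finite rank, $\mathcal L_\theta=\mathcal D+a$, where $a=\cos u_\theta-\bar m$ is smooth and has mean zero.

For a single harmonic $e_l$ with $l\in\mathbb Z^2\setminus\{0\}$, the operator $\mathcal D^{-1}e_l\mathcal D^{-1}$ is a shift with weights $1/(d(\xi)d(\xi+l))$, $\xi\in\mathbb Z^2$. We claim that these weights tend to zero as $|\xi|\to\infty$.

Otherwise, by (20), both $d(\xi)$ and $d(\xi+l)$ stay bounded along some sequence. A limit direction of this sequence is null for the quadratic part of $d$, and orthogonal to $l$ with respect to it. In two dimensions this forces $l$ to be null. That is impossible, since $L/T$ is irrational.

Summing the Fourier series of $a$, we see that $\mathcal D^{-1}a\mathcal D^{-1}$ is compact on $H^s$. So $a\mathcal D^{-1}$ has compact square, and $1+a\mathcal D^{-1}$ is Fredholm of index zero.

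As $s$ grows, the dimension of the kernel cannot increase and that of the cokernel cannot decrease. Both are therefore constant, and the kernel consists of smooth functions. By symmetry the range is orthogonal to the kernel, and it has the same codimension as the orthogonal complement. ∎

We return to Theorem 3. For each $\theta$ we look for $\zeta\in E^2$ and $\alpha\in\mathbb R^g$ such that $u=u_\theta+\zeta$ satisfies

$$\Box u+\sin u+W_u(x,u)=\sum_j\alpha_j\,\partial_{\theta_j}u_\theta,\qquad \langle\zeta,\partial_{\theta_j}u_\theta\rangle_{L^2}=0\quad(1\le j\le g).\tag{21}$$

This system depends on $\theta$ only modulo $\mathbb Z^g$. Since $H^2(\mathbb T)$ is an algebra of continuous functions, it is given by a $C^1$ map of $(\zeta,\alpha,\theta,W)$ into $H^2\times\mathbb R^g$. For $W=0$ it has the solution $\zeta=0$, $\alpha=0$. By Lemmas 10 and 11, the differential in $(\zeta,\alpha)$ is invertible there.

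By the implicit function theorem and compactness of the torus, for small $\|W\|_{C^5}$ there is a $\mathbb Z^g$-periodic solution $\zeta(\theta),\alpha(\theta)$. It tends to zero in $C^1$ as $W\to0$.

Substitute $u=u_\theta+\zeta(\theta)$ into the action:

$$\mathcal S(\theta)=\int_{\mathbb T}\left(\tfrac12u_x^2-\tfrac12u_t^2-\cos u+W(x,u)\right)dx\,dt.$$

This is a $C^1$ function on $\mathbb R^g/\mathbb Z^g$, and by (21)

$$\partial_{\theta_k}\mathcal S=\sum_j\alpha_j\,\big\langle\partial_{\theta_j}u_\theta,\ \partial_{\theta_k}u_\theta+\partial_{\theta_k}\zeta\big\rangle_{L^2}.$$

The matrix on the right is close to an invertible Gram matrix. At a maximum of $\mathcal S$ we therefore have $\alpha=0$, and $u$ is a $T$-periodic solution of (2).

The $H^2$ norm of $\zeta$ bounds the energy norm of $(\zeta,\zeta_t)$ at every time. At some time the data of $u_\theta$ lie, modulo $2\pi$, in the compact set $\{\ell/T\}\times\mathcal B\subset\mathcal O$. For small $\varepsilon$ the data of $u$ then lie in $\mathcal O$ modulo $2\pi$. It remains to shift time and subtract a multiple of $2\pi$.

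Finally, let $W$ be smooth. Lemma 11 gives the estimate

$$\|f\|_{H^2}\le\mathrm{const}\,\big(\|\mathcal L_\theta f\|_{H^2}+\|f\|_{L^2}\big),\qquad f\in E^2,$$

uniformly in $\theta$. It persists when $\cos u_\theta$ is replaced by an $H^2$-close function. Suppose that $u\in H^s_{loc}$ with an integer $s\ge2$. Take a difference quotient of (2), differentiate it $s-2$ times, and apply this estimate. The terms in which derivatives fall on the coefficients are bounded in $H^2$. Hence $u\in H^{s+1}_{loc}$, and $u$ is smooth by induction. This completes the proof of Theorem 3. ∎

On bounded time intervals, solutions of (2) depend continuously on the data and on $W$. Applying Theorem 3 to a sequence of shrinking balls, we obtain:

**Corollary.** *Let $u$ be any real finite-energy solution of (1), and let $W\in C^5$ be periodic in both arguments. For all small $\epsilon$ the equation*

$$u_{tt}-u_{xx}+\sin u+\epsilon W_u(x,u)=0$$

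*has a time-periodic solution $u^\epsilon$, with the same spatial period and topological charge as $u$, such that $u^\epsilon\to u$ as $\epsilon\to0$. The convergence is in the energy norm, uniformly on bounded time intervals.*

## 6. Appendix 1. Estimates for the monodromy matrix.

We prove Lemma 1. Expand $\Phi(x,0,z)$ in the Duhamel series around $e^{zxJ/4}$, whose norm is $e^{|\mathrm{Im}\,z|x/4}$. On bounded sets of data the $j$-th term is at most $\mathrm{const}^j\,e^{|\mathrm{Im}\,z|x/4}/j!$. This gives the uniform bound, and the Cauchy estimate gives the Lipschitz bound.

The terms containing $z^{-1}e^{uI}J$ add up to $O(|z|^{-1}e^{|\mathrm{Im}\,z|x/4})$. In each of the remaining terms of order $j\geq1$, since $IJ=-JI$, the innermost integral is

$$\frac14\int_0^{x_2}e^{z(x_2-2x_1)J/4}\,w(x_1)\,dx_1\cdot I,$$

where $x_2=x$ if $j=1$. By Plancherel's theorem, its $L^2$ norm on each horizontal line in the strip is at most $\mathrm{const}\,\|w\|_{L^2}$. For smooth $w$, integration by parts bounds it by $\mathrm{const}\,|z|^{-1}e^{|\mathrm{Im}\,z|x_2/4}$.

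The other integrations contribute the remaining exponential weight and a factor $\mathrm{const}^{j-1}/(j-1)!$. Summation proves (a) and the first part of (b). The second part follows by approximating the data with smooth ones and using the Lipschitz bound. ∎

## 7. Appendix 2. The choice of the period.

**Lemma 12.** *Let $\beta$ be a $C^1$ function on a compact interval of positive numbers with nonempty interior, and let $\mathcal E$ be a countable set. There are an irrational $\omega\notin\mathcal E$ in this interval and $\gamma>0$ such that*

$$|k^2-\omega^2j^2+\beta(\omega)|\ge\gamma$$

*for all but finitely many $(j,k)\in\mathbb Z^2$.*

*Proof.* Put $f_{jk}(\omega)=k^2-\omega^2j^2+\beta(\omega)$; it suffices to consider $j,k\ge0$. We use a standard counting argument on a Cantor set.

Fix a long initial segment of a continued fraction whose closed cylinder lies in the interval. Continue it with partial quotients $1$ and $2$. This gives a binary tree of closed intervals, and those of one level have disjoint interiors.

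For an interval $\Delta$ of the tree, let $a'/b'$ and $a/b$ be its last two convergents. Then $|\Delta|\ge1/(2b^2)$. For $\omega\in\Delta$, both $|b\omega-a|$ and $|b'\omega-a'|$ are at most $1/b$. From one level to the next, $b$ increases by a factor of at most $3$.

Call $(j,k)$ *dangerous* for $\Delta$ if $b\le j\le3b$ and $|f_{jk}(\omega)|<1$ for some $\omega\in\Delta$. In that case $|k-\omega j|\le\mathrm{const}/j$. So the integers $kb-ja$ and $kb'-ja'$ are bounded by a constant. They determine $(j,k)$, because $ab'-a'b=\pm1$. Hence there are at most $M_0$ dangerous pairs, with $M_0$ independent of $\Delta$.

Choose $l$ with $(2M_0+2)(2/3)^{l-1}\le1/2$. Since the initial segment is long, $f'_{jk}\le-\mathrm{const}\cdot b^2$ for every dangerous pair, with a positive constant. The set $\{|f_{jk}|<\gamma\}$ is thus an interval of length at most $\mathrm{const}\cdot\gamma/b^2$. Choose $\gamma<1$ so that this length is less than $9^{-l}/(2b^2)$. The set then meets at most two descendants of $\Delta$ lying $l$ levels below it.

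Discard these descendants, for every $\Delta$ and every dangerous pair. Enumerate $\mathcal E$, starting with the index $l$. At each level $i\ge l$ discard also the intervals, at most two, which contain the $i$-th point of $\mathcal E$.

Let $N_i$ be the number of intervals of level $i$ which are not discarded and have no discarded ancestor. Then $N_i=2^i$ for $i<l$, and for $i\ge l$

$$N_i\ge2N_{i-1}-2M_0N_{i-l}-2 .$$

By induction and the choice of $l$, $N_i\ge\frac32N_{i-1}$. So the tree has an infinite surviving branch.

The point $\omega$ of this branch is irrational and does not belong to $\mathcal E$. Every sufficiently large $j$ lies in $[b,3b]$ for some interval of the branch, so $|f_{jk}(\omega)|\ge\gamma$ for all $k$. For each of the remaining $j$, the inequality fails for only finitely many $k$. ∎
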